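\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\Id}{\mathsf{Id}}
\newcommand{\HH}{\mathsf H}
\newcommand{\hh}{\mathsf h}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dd}{\,\mathrm d}
\allowdisplaybreaks

\begin{document}
\title{Euclidean balls and the Brunn--Minkowski inequality in Gauss space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a symmetric convex set $K$ in $\R^n$, let $K^*$ be the centered ball of the same Gaussian measure. We prove that
$$\gamma_n\big(\lambda K+(1-\lambda)L\big)\ge\gamma_n\big(\lambda K^*+(1-\lambda)L^*\big)$$
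whenever the squared radii of $K^*$ and $L^*$ are at most $n-n^{1-c}$, where $c>0$ is universal. In this range, this is the optimal form of the Eskenazis--Moschidis inequality, and it confirms a conjecture of Livshyts. We also strengthen their inequality for sets of arbitrary measure, and deduce that the conjectured concavity power is correct at every measure up to a factor $1+o(1)$ as $n\to\infty$.
\end{abstract}

\section{Introduction}

Let $\gamma_n$ be the standard Gaussian measure on $\R^n$. Answering a question of Gardner and Zvavitch \cite{GZ10}, Eskenazis and Moschidis \cite{EM21} proved that
\begin{equation}\label{eq:EM}
\gamma_n\big(\lambda K+(1-\lambda)L\big)^{\frac1n}\ge\lambda\gamma_n(K)^{\frac1n}+(1-\lambda)\gamma_n(L)^{\frac1n}
\end{equation}
for all nonempty symmetric convex sets $K,L$ and $\lambda\in(0,1)$. We express this by saying that $\gamma_n^{1/n}$ is \emph{concave}. Ehrhard's inequality \cite{Ehr83} says that $\Phi^{-1}\circ\gamma_n$ is concave, even without symmetry, where $\Phi$ is the Gaussian distribution function. Neither inequality is attained by two distinct symmetric convex bodies, and \cite{EM21} asks for the optimal function to put in place of $t^{1/n}$.

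For Lebesgue measure, the Brunn--Minkowski inequality says that the radius of the ball of equal volume is concave. Let $B$ be the Euclidean unit ball and $\Psi_n(r)=\gamma_n(rB)$. The Gaussian analogue, the concavity of $\Psi_n^{-1}\circ\gamma_n$, is false by an argument of Barthe \cite[p.~5350]{GZ10}. Our main result is that it is true up to radius $(1-o(1))\sqrt n$.

\begin{theorem}\label{thm:ball}
There is a universal constant $c>0$ such that for every $n\ge2$, with $r_n=\sqrt{n-n^{1-c}}$, the function $\min\{\Psi_n^{-1}\circ\gamma_n,r_n\}$ is concave. In particular, if $K,L$ are nonempty symmetric convex sets in $\R^n$ of Gaussian measure at most $\Psi_n(r_n)$, then for every $\lambda\in(0,1)$,
\begin{equation}\label{eq:main}
\Psi_n^{-1}\big(\gamma_n(\lambda K+(1-\lambda)L)\big)\ge\lambda\Psi_n^{-1}\big(\gamma_n(K)\big)+(1-\lambda)\Psi_n^{-1}\big(\gamma_n(L)\big).
\end{equation}
\end{theorem}

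Any two centered balls give equality in \eqref{eq:main}. It is therefore the best possible lower bound for $\gamma_n(\lambda K+(1-\lambda)L)$ in terms of $\gamma_n(K)$ and $\gamma_n(L)$. For large $n$ it applies to all sets of measure at most $\exp(-n^{1-2c})$. Our second result has no restriction on the measure.

\begin{theorem}\label{thm:all}
For $a\in[0,1]$, define $s_n(a)\in[0,1]$ as the solution of $se^{(1-s^2)/2}=a^{1/n}$. Then for all nonempty symmetric convex sets $K,L$ in $\R^n$ and every $\lambda\in(0,1)$,
$$s_n\big(\gamma_n(\lambda K+(1-\lambda)L)\big)\ge\lambda s_n\big(\gamma_n(K)\big)+(1-\lambda)s_n\big(\gamma_n(L)\big).$$
\end{theorem}

Since $se^{(1-s^2)/2}$ is increasing and strictly concave on $[0,1]$, Theorem \ref{thm:all} strengthens \eqref{eq:EM}.

\subsection{The symmetric Ehrhard problem}
Call a symmetric convex body \emph{smooth} if its boundary is $C^\infty$ with positive curvature. Given such a body $K$ and an even $f\in C^\infty(\mathbb S^{n-1})$, let $K_t$ have support function $h_K+tf$ for small $|t|$, and put $G(t)=\gamma_n(K_t)$. Following Livshyts \cite{Liv21}, the \emph{concavity power} $p(K)$ is the largest $p$ such that
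$$-(\log G)''(0)\ge p\,(\log G)'(0)^2\qquad\text{for all }f.$$
Let $p_n(a)$ be the infimum of $p(K)$ over smooth bodies with $\gamma_n(K)=a$. For an increasing function $\Psi$, let $q_\Psi(a)$ be the value of $-(\log\Psi)''/((\log\Psi)')^2$ at $\Psi^{-1}(a)$, and write $q_k=q_{\Psi_k}$. Dilates of the cylinders $B_2^k\times\R^{n-k}$ show that $p_n\le q_k$ for $k\le n$. Livshyts conjectured that
\begin{equation}\label{eq:conj}
p_n(a)=\min_{1\le k\le n}q_k(a),\qquad a\in(0,1).
\end{equation}
Theorem \ref{thm:ball} proves \eqref{eq:conj} for $a\le\Psi_n(r_n)$. We do not settle \eqref{eq:conj} for larger $a$, but we obtain it asymptotically.

\begin{corollary}\label{cor}
There is a sequence $\e_n\to0$ such that $p_n(a)\ge(1-\e_n)\min\{q_1(a),q_n(a)\}$ for all $a\in(0,1)$.
\end{corollary}

\subsection{Earlier approaches}
Write $m(K)=\gamma_n(K)^{-1}\int_K|x|^2\dd\gamma_n$ and $m_R=m(RB)$, and let $a=\Psi_n(R)$. The $L^2$ method of Kolesnikov--Milman \cite{KM18} and Kolesnikov--Livshyts \cite{KL21} was used in \cite{EM21} to prove $p_n(a)\ge\frac1n+\frac{m_R}{n^2}$. Livshyts \cite{Liv21} improved this to
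$$p_n(a)\ge\frac1{n-m_R}+\frac{\Psi_1^{-1}(a)^2}{4e^2n^2}.$$
For $R^2=\kappa n$ with $\kappa<1$ fixed and $n\to\infty$, these two results and Ehrhard's inequality bound $np_n(a)$ from below by
$$1+\kappa,\qquad\frac1{1-\kappa},\qquad\frac1{\kappa-1-\log\kappa}$$
respectively. All three are smaller than the true limit, which by Theorem \ref{thm:ball} is $\frac{1+\kappa}{(1-\kappa)^2}$.

Other work extends \eqref{eq:EM} in different directions. It holds for rotationally invariant log-concave measures \cite{CR23}. By \cite{Sar16,LMNZ17}, the recently announced proof of the logarithmic Brunn--Minkowski conjecture \cite{OAI26} gives it for all even log-concave measures. There are also entropic forms \cite{AR23,AL25}, versions with several covariances or without symmetry \cite{MNT26,Amm26}, and results for sets containing the origin \cite{Yan26}. We use none of these results. To our knowledge, $p_n(a)$ had not been determined for any $n\ge2$ and $a\in(0,1)$.

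\subsubsection{The local problem}
As in \cite{KL21,EM21,Liv21}, it is enough to bound $p_n$. Suppose that $\Psi'>0$ and $p_n\ge q_\Psi$ on $(0,\Psi(r))$. Along a Minkowski segment between smooth bodies, the chain rule gives $(\Psi^{-1}\circ G)''\le0$ wherever $G<\Psi(r)$. So $\min\{\Psi^{-1}\circ G,r'\}$ is locally concave, hence concave, for each $r'<r$. By approximation, $\min\{\Psi^{-1}\circ\gamma_n,r\}$ is concave on all nonempty symmetric convex sets.

Let $I(\beta)=\frac12(\beta-1-\log\beta)$. For $\Psi(s)=e^{-nI(s^2)}$ on $[0,1]$, we have $\Psi^{-1}=s_n$ and $q_\Psi(\Psi(s))=\frac{1+s^2}{n(1-s^2)^2}$. Theorems \ref{thm:all} and \ref{thm:ball} thus follow from the two parts of the next statement.

\begin{theorem}\label{thm:local}
Let $K$ be a smooth body in $\R^n$ with $\gamma_n(K)=a=e^{-nI(\beta)}$, where $\beta\in(0,1)$.
\begin{enumerate}
\item[(i)] We have $m(K)\ge n\beta$ and
$\displaystyle p(K)\ge\frac{1+\beta}{n(1-\beta)^2}+\frac{m(K)-n\beta}{3n^2(1-\beta)^2}$.
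\item[(ii)] If $n\ge2$ and $a\le\Psi_n(r_n)$, then $p(K)\ge q_n(a)$.
\end{enumerate}
\end{theorem}

The idea of bounding the entropy of a coupling comes from Aishwarya--Rotem and Aishwarya--Li \cite{AR23,AL25}. Our coupling uses the F\"ollmer process \cite{Leh13}, in the martingale form developed by Eldan, Mikulincer and Zhai \cite{EMZ20,EMi20}. It is studied in Section \ref{sec:2} and gives part (i) in Section \ref{sec:3}. Part (i) reduces part (ii) to bodies with $m(K)$ close to $m_R$. In Section \ref{sec:4} we replace such a body by a log-concave measure, built from one of Ball's bodies \cite{Bal88}, which is exactly Gaussian when $K$ is a ball. This is what makes the final inequality exact. Corollary \ref{cor} is proved in Section \ref{sec:5}.

\section{A coupling inequality}\label{sec:2}

We write $\hh(X)$ for differential entropy and $\HH(X)=-\hh(X)+\frac12\E|X|^2+\frac n2\log2\pi$ for entropy relative to $\gamma_n$. Matrix norms are Hilbert--Schmidt norms, and $C$ denotes universal constants.

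Fix $0<\alpha\le\beta<1$ and a closed set $\Omega$, and let $\beta_\Omega=\alpha\mathbf 1_\Omega+\beta\mathbf 1_{\Omega^c}$. An even function $V$ is \emph{admissible} if $V-\frac\alpha2|x|^2$ is convex and $V-\frac\beta2|x|^2$ is locally convex off $\Omega$. When $\Omega=\emptyset$ and $\alpha=\beta$, we allow $V=\infty$ outside a convex body. Put
$$\Lambda(\beta)=\frac{4+2\beta}{3\beta},\qquad\mathrm{err}(\pi)=Cn\alpha^{-6}\pi\log(e/\pi),$$
with $C$ large enough.

\begin{proposition}\label{prop:coupling}
Any two probability measures with admissible potentials have a coupling $(X_+,X_-)$ with the following property. Let $M=\frac12(X_++X_-)$, $W=\frac12(X_+-X_-)$, $\HH_\pm=\HH(X_\pm)$ and
$$\mathcal G=\hh(M)-\frac{\hh(X_+)+\hh(X_-)}2+\frac12\E\,\beta_\Omega(M)|W|^2.$$
Let $\pi$ be the largest of the probabilities that $X_+$, $X_-$ or $M$ lies in $\Omega$. Then $\mathcal G\ge\frac\alpha2\E|W|^2$ and
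\begin{equation}\label{eq:coupling}
\Big(\frac{\HH_+-\HH_-}2\Big)^2\le2\mathcal G\Big(\Lambda(\beta)\frac{\HH_++\HH_-}2+\mathrm{err}(\pi)\Big).
\end{equation}
\end{proposition}

\begin{proof}
We use the following facts from \cite[Section 2]{EMi20}. Let $(B_s)$ be a Brownian motion with filtration $(\mathcal F_s)$. A centered log-concave law $e^{-V}\dd x$ is realized by $X=\int_0^1\Gamma_s\dd B_s$, where $\Gamma_s=\Cov(X|\mathcal F_s)/(1-s)$. The conditional law of $X$ given $\mathcal F_s$ has potential $V+\frac{s|x|^2}{2(1-s)}$ plus an affine function. Finally,
\begin{equation}\label{eq:follmer}
\HH\Big(\int_0^1F_s\dd B_s\Big)\le\frac12\int_0^1\frac{\E\|F_s-\Id\|^2}{1-s}\dd s
\end{equation}
for bounded adapted positive definite $F$, with equality for $F=\Gamma$.

First let $X$ be either of $X_\pm$. Put $w(s)=s+\beta(1-s)$ and $v(s)=\E\|\Gamma_s-\Id\|^2$. The Brascamp--Lieb inequality \cite{BL76}, which extends to admissible potentials by mollification, gives $\Gamma_s\le\alpha^{-1}\Id$ and
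$$\Gamma_s\le\E\Big[\frac1{s+(1-s)\beta_\Omega(X)}\Big|\mathcal F_s\Big]\Id\le\Big(\frac1{w(s)}+\frac{1-s}{\alpha^2}\mathbb P(X\in\Omega|\mathcal F_s)\Big)\Id.$$
Since $\Cov(X|\mathcal F_s)$ has drift $-\Gamma_s^2$, the process $\Gamma_s$ has drift $(\Gamma_s-\Gamma_s^2)/(1-s)$. By It\^o's formula, in the sense of distributions,
$$v'\ge-\frac2{1-s}\E\operatorname{tr}\Gamma_s(\Gamma_s-\Id)^2\ge-\frac{2v}{(1-s)w}-\zeta,\qquad\zeta=2n\pi\alpha^{-4}.$$
Hence $\frac{w^2v}{(1-s)^2}+\frac\zeta{1-s}$ is nondecreasing, while $1/w$ is decreasing. Chebyshev's integral inequality for the measure $(1-s)w^{-2}\dd s$ gives
$$\int_0^1\frac{v\dd s}{(1-s)w}\le\frac{\int_0^1(1-s)w^{-3}\dd s}{\int_0^1(1-s)w^{-2}\dd s}\Big(2\HH(X)+\frac\zeta\beta\Big).$$
The numerator is $1/(2\beta^2)$. The denominator is
$$\frac{1-\beta+\beta\log\beta}{\beta(1-\beta)^2}=\frac1\beta\sum_{j\ge0}\frac{(1-\beta)^j}{(j+1)(j+2)}\ge\frac1{2\beta}\sum_{j\ge0}\Big(\frac{1-\beta}3\Big)^j=\frac3{2\beta(2+\beta)}.$$
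Therefore
\begin{equation}\label{eq:cheb}
\int_0^1\frac{v\dd s}{(1-s)w}\le\Lambda(\beta)\HH(X)+Cn\alpha^{-6}\pi.
\end{equation}

Now realize $X_+$ and $X_-$ with the same Brownian motion. Let $\bar\Gamma=\frac12(\Gamma^++\Gamma^-)$ and $\Delta=\frac12(\Gamma^+-\Gamma^-)$. By \eqref{eq:follmer} for $F=\bar\Gamma$, the parallelogram law, and $\E|W|^2=\int_0^1\E\|\Delta_s\|^2\dd s$,
$$2\mathcal G\ge\int_0^1\frac s{1-s}\E\|\Delta_s\|^2\dd s+\E\,\beta_\Omega(M)|W|^2.$$
Let $P_s=(\bar\Gamma_s-\Id)/w(s)$ and $Y=\int_0^1P_s\dd B_s$. Since $\frac w{1-s}=\frac s{1-s}+\beta$,
$$\frac{\HH_+-\HH_-}2=\int_0^1\frac{\E\langle\bar\Gamma_s-\Id,\Delta_s\rangle}{1-s}\dd s=\int_0^1\frac s{1-s}\E\langle P_s,\Delta_s\rangle\dd s+\beta\,\E\langle Y,W\rangle.$$
By Cauchy--Schwarz, the square of this is at most $2\mathcal G$ times
$$\int_0^1\frac s{1-s}\E\|P_s\|^2\dd s+\E\frac{\beta^2|Y|^2}{\beta_\Omega(M)}\le\int_0^1\frac{\E\|\bar\Gamma_s-\Id\|^2}{(1-s)w}\dd s+\frac1\alpha\E|Y|^2\mathbf 1_{M\in\Omega}.$$
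The last integral is bounded using convexity and \eqref{eq:cheb}. The operator norm of $P_s$ is at most $\alpha^{-2}$, so each coordinate of $Y$ is subgaussian with constant $\alpha^{-2}$. Thus $\E|Y|^2\mathbf 1_{M\in\Omega}\le Cn\alpha^{-4}\pi\log(e/\pi)$, and \eqref{eq:coupling} follows.
\end{proof}

We will also need an infinitesimal form of this inequality.

\begin{lemma}\label{lem:var}
For small $|t|$, let $V(t,\cdot)$ be finite admissible functions. Assume that $V_0=V(0,\cdot)$ has Lipschitz gradient and that
\begin{equation}\label{eq:three}
\tfrac12V(t,x+w)+\tfrac12V(-t,x-w)\ge V_0(x)+\tfrac12\beta_\Omega(x)|w|^2\qquad(x,w\in\R^n).
\end{equation}
Assume also that $V=V_0+t\dot V+\frac{t^2}2\ddot V+o(t^2)$ for almost every $x$, with $\dot V/|x|$ and $(V-V_0-t\dot V)/t^2$ uniformly bounded. Let $\mu\propto e^{-V_0}$ be a probability measure, and put $\ell=\frac12|x|^2-V_0$ and $\Lambda_\mu=\Lambda(\beta)\HH(\mu)+\mathrm{err}(\mu(\Omega))$. Then for every $\epsilon\in\R$,
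\begin{equation}\label{eq:var}
\Var_\mu(\dot V-\epsilon\ell)\le\E_\mu\ddot V+\epsilon^2\Lambda_\mu.
\end{equation}
In particular, $\Var_\mu\ell\le\Lambda_\mu$.
\end{lemma}

\begin{proof}
Let $\mathcal Z(t)=\log\int e^{-V(t,\cdot)+\epsilon t\ell}$. The potentials $V(\pm t,\cdot)\mp\epsilon t\ell$ are admissible with parameters $\alpha-O(|t|)$, $\beta-O(|t|)$ and $\Omega$. Couple the corresponding laws by Proposition \ref{prop:coupling}. The Gibbs variational principle gives
$$\mathcal Z(\pm t)=\hh(X_\pm)-\E V(\pm t,X_\pm)\pm\epsilon t\,\E\ell(X_\pm),\qquad\mathcal Z(0)\ge\hh(M)-\E V_0(M).$$
The entropy of $X_\pm$ relative to $\mu$ is $O(t^2)$, and $\log\frac{\mathrm d\mu}{\mathrm d\gamma_n}-\ell$ is constant. So $\E\ell(X_+)-\E\ell(X_-)=\HH_+-\HH_-+O(t^2)$. By \eqref{eq:three},
$$\mathcal Z(0)-\frac{\mathcal Z(t)+\mathcal Z(-t)}2\ge\mathcal G-\epsilon t\,\frac{\HH_+-\HH_-}2-O(|t|^3).$$
In particular $\mathcal G\to0$ as $t\to0$. Hence $W\to0$ in $L^2$, $M\to\mu$ in law, and $\limsup\pi\le\mu(\Omega)$. By \eqref{eq:coupling}, the right side is at least $-\frac12\epsilon^2t^2\Lambda_\mu-o(t^2)$. By dominated convergence, the left side is $\frac{t^2}2\big(\E_\mu\ddot V-\Var_\mu(\dot V-\epsilon\ell)\big)+o(t^2)$. This proves \eqref{eq:var}. For the last assertion, take $V(t,\cdot)=V_0$.
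\end{proof}

\section{Proof of Theorem \ref{thm:local}(i)}\label{sec:3}

If $G'(0)=0$, the required inequality follows from the log-concavity of $\gamma_n$. Otherwise, rescale $f$ so that $(\log G)'(0)=n(1-\beta)$. Put $t=\tau/(1-\tau)$ and
$$\widehat K_\tau=(1-\tau)K_t,\qquad\beta_\tau=\frac\beta{(1-\tau)^2}=\beta(1+t)^2,\qquad\omega_\tau=\frac{\beta_\tau}{1-\beta_\tau}.$$
The support function of $\widehat K_\tau$ is $h_K+\tau(f-h_K)$, which is affine in $\tau$. The function
$$J(\tau)=\frac{-\log G(t)-nI(\beta_\tau)}{1-\beta_\tau}$$
satisfies $J(0)=J'(0)=0$.

If $Y$ takes values in $\widehat K_\tau/\sqrt\beta$, then $\sqrt{\beta_\tau}\,Y$ takes values in $K_t$, so $-\log G(t)\le\HH(\sqrt{\beta_\tau}\,Y)$. This rearranges to
\begin{equation}\label{eq:gibbs}
J(\tau)\le\omega_\tau\HH(Y)-\hh(Y)+\tfrac n2\log2\pi e.
\end{equation}
Equality holds for the vector $Y_\tau$ with density proportional to $e^{-\beta_\tau|x|^2/2}$ on $\widehat K_\tau/\sqrt\beta$. At $\tau=0$ it reads
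$$\HH(Y_0)=\frac{1-\beta}{2\beta}\big(m(K)-n\beta\big),$$
so $m(K)\ge n\beta$.

For $\tau>0$, couple $X_\pm=Y_{\pm\tau}$ by Proposition \ref{prop:coupling}, with $\Omega=\emptyset$ and both parameters equal to $\beta_{-\tau}<\beta$. Then $M\in\widehat K_0/\sqrt\beta$. Let a bar denote the average of the values at $\pm\tau$. We have $\HH(M)=\bar\HH-(\hh(M)-\bar\hh)-\frac12\E|W|^2$. So \eqref{eq:gibbs} at $0$, and its equality case at $\pm\tau$, give
\begin{align*}
\bar J-J(0)&\ge(\bar\omega-\omega_0)\bar\HH+\frac{\omega_\tau-\omega_{-\tau}}2\cdot\frac{\HH_+-\HH_-}2+\frac{\mathcal G}{1-\beta}\\
&\ge\Big(\bar\omega-\omega_0-\frac{1-\beta}2\Lambda(\beta_{-\tau})\Big(\frac{\omega_\tau-\omega_{-\tau}}2\Big)^2\Big)\bar\HH,
\end{align*}
where the second step uses \eqref{eq:coupling}. Now $\omega_0'=\frac{2\beta}{(1-\beta)^2}$ and $\omega_0''=\frac{2\beta(3+\beta)}{(1-\beta)^3}$. Letting $\tau\to0$,
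$$(1-\beta)J''(0)\ge\frac{2\beta}{(1-\beta)^2}\big(3+\beta-2\beta\Lambda(\beta)\big)\HH(Y_0)=\frac{m(K)-n\beta}3.$$
The left side equals $-(\log G)''(0)-n(1+\beta)$. Dividing by $(\log G)'(0)^2=n^2(1-\beta)^2$ completes the proof.\qed

\section{Proof of Theorem \ref{thm:local}(ii)}\label{sec:4}

Write $a=\Psi_n(R)$, $b=R^2=\kappa n$ and $\delta=1-\kappa>0$.

\subsection{Reduction to bodies close to the ball}
Integration by parts gives $R\Psi_n'(R)/\Psi_n(R)=n-m_R$. If $X$ is Gaussian conditioned on $RB$, then $\log(R/|X|)$ is stochastically dominated by an exponential variable of rate $n-b$. Hence $0\le b-m_R\le2\kappa/\delta$, and
\begin{equation}\label{eq:qn}
q_n(a)=\frac{1+b-m_R}{n-m_R}\le\frac{1+\kappa}{n(1-\kappa)^2}.
\end{equation}
Part (i), applied to $RB$, gives $n\beta\le m_R\le n\kappa$. Stirling's formula gives $a\ge\frac{\sqrt n}{C(n-m_R)}e^{-nI(\kappa)}$. Since $-xI'(x)\ge\delta/2$ for $x\le\kappa$, it follows that
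\begin{equation}\label{eq:kb}
0\le\log\frac\kappa\beta\le\frac2{n\delta}\log\frac{C(n-m_R)}{\sqrt n}.
\end{equation}
The derivative of $\frac{1+x}{(1-x)^2}$ is at most $4\delta^{-3}$ on $[0,\kappa]$. So part (i), \eqref{eq:qn} and \eqref{eq:kb} prove $p(K)\ge q_n(a)$ unless
\begin{equation}\label{eq:near}
m(K)-m_R\le C\kappa\delta^{-4}\log n.
\end{equation}
We assume \eqref{eq:near} from now on.

As before we may suppose $G'(0)\ne0$, and we rescale $f$ so that $G(t)-\Psi_n(R(1+t))$ has vanishing derivative at $0$. We must show that its second derivative is nonpositive. Let $L_\tau=\widehat K_\tau/R$ and $L=L_0$. Let $\sigma$ be the measure with density proportional to $e^{-b|x|^2/2}$, normalized by $\sigma(B)=\sigma(L)=1$. Put
$$\nu=(\mathbf 1_L-\mathbf 1_B)\sigma,\qquad A_j=\int(|x|^2-1)^j\dd\nu,\qquad\bar A_j=\int\big||x|^2-1\big|^j\dd|\nu|.$$
Then $\nu(\R^n)=0$ and $A_1=\bar A_1=(m(K)-m_R)/b$. For a function $\varphi$ of $y=|x|^2$, define
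$$\partial[\varphi]=\frac{\mathrm d}{\mathrm d\tau}\Big|_{\tau=0}\int_{L_\tau}\varphi(|x|^2)\dd\sigma,\qquad Q=-\frac{\mathrm d^2}{\mathrm d\tau^2}\Big|_{\tau=0}\log\sigma(L_\tau)\ge0.$$
Up to a smooth positive factor, $G(t)-\Psi_n(R(1+t))$ equals
$$\int(\mathbf 1_{L_\tau}-\mathbf 1_B)\exp\Big(-\frac b2\big((1-\tau)^{-2}-1\big)(|x|^2-1)\Big)\dd\sigma.$$
Differentiating once gives $\partial[1]=bA_1$. Differentiating twice, our goal becomes
\begin{equation}\label{eq:goal}
T:=Q-b^2A_1^2+2b\,\partial[y-1]+3bA_1-b^2A_2\ge0.
\end{equation}

We use the basic estimate of the $L^2$ method \cite{KM18,KL21}. Let $u$ solve $\Delta u-b\langle x,\nabla u\rangle=\partial[1]$ in $L$, with normal derivative equal to the normal velocity of $\partial L_\tau$ at $\tau=0$. Then $u$ is even and
\begin{equation}\label{eq:reilly}
Q\ge\int_L\|\nabla^2u\|^2+b|\nabla u|^2\dd\sigma.
\end{equation}
If $F$ is Lipschitz on $L$ and equals $\varphi(|x|^2)$ on $\partial L$, the divergence theorem therefore gives
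\begin{equation}\label{eq:ext}
|\partial[\varphi]|\le bA_1\|F\|_1+\sqrt{Q/b}\,\|\nabla F\|_2,
\end{equation}
with norms taken in $L^p(L,\sigma)$.

Let $\rho_\tau$ be the radial function of $L_\tau$, and let $\mathrm d\theta$ be the uniform probability measure on the sphere. In integrals over the sphere, $y$ stands for $\rho_0(\theta)^2$.

\subsection{Bounded dimension}\label{sec:bounded}
Fix $n\ge2$. We show that \eqref{eq:goal} holds when $b$ is small enough in terms of $n$. By \eqref{eq:near}, $\int_L|x|^2\dd\sigma\le C_n$. Markov's inequality shows that $L\cap C_nB$ has volume at least $c_n$, so $L\supseteq c_nB$. Taking the convex hull of $c_nB$ and a point of $L$, and using $\sigma(L)=1$, we get $L\subseteq C_nB$ for small $b$.

Consequently $A_1$ is comparable to $\int(y-1)^2\dd\theta$, and $A_1^2+|A_2|\le C_nA_1$. Since $\nabla u$ is odd, the trace and Poincar\'e inequalities and \eqref{eq:reilly} give $\int_{\partial L}|\nabla u|^2\le C_nQ$. Thus $|\partial[y-1]|\le C_n\sqrt{QA_1}$, and $T\ge(3b-C_nb^2)A_1\ge0$.

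It now suffices to prove \eqref{eq:goal} for $n\ge n_0$ and $\delta\ge n^{-c_0}$, for some universal $n_0$ and $c_0\in(0,\frac1{10})$. Indeed, one can then choose $c\le c_0$ so small that the argument above covers $b\le n-n^{1-c}$ for all $n<n_0$.

\emph{For the rest of this section, $X\lesssim Y$ and $X=O(Y)$ mean $|X|\le(C\delta^{-1}\log n)^CY$.} We choose $c_0$ and $n_0$ so that each of the finitely many such factors that occur is at most $n^{1/10}$. Put
$$D=\tfrac12n\delta A_1,\qquad\omega=\kappa/\delta,\qquad S=Q+\kappa D.$$
Then $bA_1=2\omega D$, and $D\lesssim1$ by \eqref{eq:near}.

\subsection{A measure which is Gaussian when $L=B$}
Let $k=\frac n2-1$ and $U_j(y)=\int_0^1s^{j-1}e^{-bys/2}\dd s$. For $y\ge0$, define
$$\Theta(y)=\Big(\frac{U_k(1)}{U_k(y)}\Big)^{1/k},\qquad\Xi=\Theta-y\Theta',\qquad z=\frac y\Theta,\qquad\psi=\frac{2y^{n/2}e^{-by/2}}{U_{k+1}(1)}.$$
In the coordinates $y=|x|^2$ and $\theta$, the measure $\sigma$ is $\frac{\psi(y)}{2y}\dd y\dd\theta$. Also $\Theta(1)=z(1)=1$.

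\begin{lemma}\label{lem:theta}
We have $\Xi>0$, $0<\Theta'\le\frac b{2k}\Theta$ and $0\le\Theta''\le\Theta'^2/\Theta$. Moreover, $\Theta'(1)=\kappa(1+O(1/n))$, $\kappa/10\le\Theta'\le C\kappa$, and
\begin{equation}\label{eq:weight}
nz^{n/2}\,\Xi=c_1\psi\qquad\text{for a constant }c_1=1+O(1/n).
\end{equation}
\end{lemma}

\begin{proof}
Let $\bar s$ and $v$ be the mean and variance of the probability density proportional to $s^{k-1}e^{-rs}$ on $[0,1]$, where $r=by/2$. Then
$$\frac{\Theta'}\Theta=\frac b{2k}\bar s,\qquad\frac{\Theta''}\Theta=\frac{b^2}{4k^2}(\bar s^2-kv).$$
Integration by parts gives $jU_j-rU_{j+1}=e^{-r}$. The case $j=k$ shows that $k-r\bar s>0$ and $\Xi=\Theta e^{-r}/(kU_k)$. This yields \eqref{eq:weight} with $c_1=n\bar s(1)/(2k)$. The cases $j=k,k+1$ together give
$$r(\bar s^2-kv)=(k-r\bar s)\big(k-(k+1)\bar s\big),$$
which is nonnegative because $\bar s\le k/(k+1)$. Exponential domination, as above, gives $\bar s(1)=1-O(1/n)$.

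The lower bound on $\Theta'$ follows from $(\log\Theta')'\le b/(2k)$. For $y\le1/\kappa$, the upper bound follows from $\Theta\le C$. For larger $y$, use that $\Theta'\le\Theta/y$ and that $\Theta/y$ decreases.
\end{proof}

It follows that $\Theta\ge1/C$. The function $z$ is increasing and concave, with $z'=\Xi/\Theta^2\le C$, $|z''|\le C\kappa$ and $z'(1)=\Xi(1)=\delta(1+O(1/n))$. Hence
\begin{equation}\label{eq:taylor}
\Theta^{-1}=1+O(\kappa|y-1|),\qquad\frac{(z-1)^j}\Theta=\Xi(1)^j(y-1)^j+O(\kappa|y-1|^{j+1})\quad(j=1,2).
\end{equation}

Fix a small $\tau_0>0$. Let $\mathcal N$ be the gauge of the convex body $\{(\tau,x):|\tau|\le\tau_0,\ x\in L_\tau\}$ in $\R^{n+1}$, and let $N=\mathcal N(\sqrt n\,t,x)$. Define
\begin{equation}\label{eq:V}
V(t,x)=\frac{N^2}2\,\Theta\Big(\frac{|x|^2}{N^2}\Big)=\sup_{v\ge0}\frac{\Xi(v)N^2+\Theta'(v)|x|^2}2.
\end{equation}
The second equality holds by the convexity of $\Theta$, and the supremum is attained at $v=|x|^2/N^2$. The function $V$ is $2$-homogeneous in $(t,x)$, and it is smooth where $|t|/|x|$ is small. So it satisfies the regularity assumptions of Lemma \ref{lem:var}. By \eqref{eq:V}, it satisfies the convexity assumptions with $\Omega=\emptyset$ and both parameters equal to $\alpha:=\Theta'(0)$.

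We have $V_0=|x|^2/(2z)$, with $z$ evaluated at $\rho_0(\theta)^2$. Let $\mu$ and $\ell$ be as in Lemma \ref{lem:var}; all expectations below refer to $\mu$. The direction $\theta$ has density $z^{n/2}/Z$, where $Z=\int z^{n/2}\dd\theta$. The variable $\chi^2=|x|^2/z$ is an independent chi-square variable with $n$ degrees of freedom. Also
$$\ell=\tfrac12\chi^2(z-1),\qquad\HH(\mu)=\E\ell-\log Z.$$
By \eqref{eq:weight}, the derivative of $z^{n/2+j}$ is $c_1(1+\frac{2j}n)\frac{z^j}\Theta\frac\psi{2y}$. Integrating from $1$ to $\rho_0(\theta)^2$ and then over the sphere gives the following identities, in which the integrands are evaluated at $|x|^2$:
\begin{equation}\label{eq:exact}
\begin{gathered}
Z=1+c_1\int\frac{\mathrm d\nu}\Theta,\qquad\E\ell=\frac{c_1}Z\int\frac{\frac n2(z-1)+z}\Theta\dd\nu,\\
\E\ell^2=\frac{c_1n(n+2)}{4Z}\int\frac{(z-1)^2+\frac4nz(z-1)}\Theta\dd\nu.
\end{gathered}
\end{equation}
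Since $\nu(\R^n)=0$, these imply $Z=1+O(D/n)$ and $|\E\ell|+\HH(\mu)\lesssim D$.

\subsection{Moment estimates}
Let $\eta(\theta)=\min\{(1-y)_+,1/n\}$. For $v\le1$ we have $n\delta v^{n/2}\le\psi(v)\le nv^{n\delta/2}$. Integrating along rays gives
\begin{equation}\label{eq:inner}
n\int\eta^2\dd\theta\lesssim A_1,\qquad\int_{B\setminus L}(1-|x|^2)^4\dd\sigma\lesssim n\int\eta^5\dd\theta\lesssim\frac{A_1}{n^3},\qquad\int_B(1-|x|^2)^j\dd\sigma\lesssim n^{-j}
\end{equation}
for $j=1,2$.

\begin{lemma}\label{lem:mom}
For $j\le4$ we have $\bar A_j\lesssim A_1b^{1-j}$. Moreover, $\E\ell$ and $\HH(\mu)$ both equal $D(1+O(1/n))$, and
\begin{equation}\label{eq:A2}
b^2A_2=4\omega^2\Var\ell+4\omega^2D^2-8\omega^2D+O(\kappa D/n).
\end{equation}
\end{lemma}

\begin{proof}
For $|\vartheta|\le\alpha/4$, the potential of $\mu_\vartheta\propto e^{\vartheta\ell}\mu$ is $\frac\alpha2$-strongly convex, and the function associated to it in Lemma \ref{lem:var} is $(1+\vartheta)\ell$. That lemma gives $\Var_{\mu_\vartheta}\ell\le C\HH(\mu_\vartheta)/\kappa$. Since $\frac{\mathrm d}{\mathrm d\vartheta}\HH(\mu_\vartheta)=(1+\vartheta)\Var_{\mu_\vartheta}\ell$, Gr\"onwall's lemma gives $\HH(\mu_\vartheta)\le C\HH(\mu)$. Therefore
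$$\log\E e^{\vartheta(\ell-\E\ell)}\le C\vartheta^2\HH(\mu)/\kappa.$$
Take $\vartheta=\pm\alpha/(4+4\HH(\mu))$ and use $x^4\le24(\cosh x-1)$. We obtain $\E\ell^4\lesssim D/\kappa^3$, that is,
\begin{equation}\label{eq:four}
\int z^{n/2}(z-1)^4\dd\theta\lesssim A_1/b^3.
\end{equation}

Consider a direction with $y>1$. The mass of the corresponding ray in $L$ is
$$\int_0^y\frac{\psi(v)}{2v}\dd v=z^{n/2}\frac{\Theta'(y)}{\Theta'(1)}\le Cz^{n/2}.$$
Truncating a gamma distribution from above decreases its moments, so the mean of $v^4$ along this ray is at most $C\kappa^{-4}$. The ray thus contributes at most $Cz^{n/2}\min\{y-1,1/\kappa\}^4$ to $\bar A_4$. On $[1,1+\frac\delta{4\kappa}]$ we have $z'\ge(1-\frac{by}{2k})/\Theta\ge\delta/C$. Hence $\min\{y-1,1/\kappa\}\lesssim z-1$.

Now \eqref{eq:four} and \eqref{eq:inner} give $\bar A_4\lesssim A_1/b^3$, and H\"older's inequality gives the cases $j=2,3$. Inserting \eqref{eq:taylor} in \eqref{eq:exact}, we find
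$$\E\ell=D+O(D/n),\qquad4\omega^2\E\ell^2=b^2A_2+8\omega^2D+O(\kappa D/n).$$
The remaining assertions follow.
\end{proof}

\begin{lemma}\label{lem:sharp}
Inequality \eqref{eq:var} holds for $V$ with $\Lambda_\mu$ replaced by a number $\Lambda_*=(1+O(n^{-1/4}))\Lambda(\kappa)D$.
\end{lemma}

\begin{proof}
Put $\e_0=n^{-1/4}$. If $\kappa\le\e_0$, then $\alpha=\kappa(1+O(\e_0))$ and we take $\Omega=\emptyset$.

Otherwise, use the parameters $\alpha$ and $\Theta'(1-2\e_0)=\kappa(1+O(\e_0))$. Let $\Omega$ be the union of an arbitrarily small ball and the cone over $\Sigma=\{\theta:y\le1-\e_0\}$. By \eqref{eq:V}, the convexity assumptions of Lemma \ref{lem:var} hold for small $|t|$. It remains to bound $\mathrm{err}(\pi)$ for $\pi=Z^{-1}\int_\Sigma z^{n/2}\dd\theta$, and we may assume $\Sigma\neq\emptyset$.

On $\Sigma$ we have $z\le1-\Xi(1)\e_0$ by concavity, and $\Sigma$ has measure $O(D)$ by \eqref{eq:inner}. Hence $\pi\le e^{-\sqrt n}D$. Moreover, $L$ lies in a slab of half-width $\sqrt{1-\e_0}$. So $y\le1-\e_0/2$ on a cap of measure at least $n^{-n}$, and $D\ge n^{-2n}$ by \eqref{eq:inner}. Since $\alpha\ge\e_0/10$, we conclude that $\mathrm{err}(\pi)\le n^Ce^{-\sqrt n}D\le D/n$.
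\end{proof}

\subsection{The first and second variations}

\begin{lemma}\label{lem:mismatch}
If $\varphi(1)=0$ and $|\varphi'(y)|\le C\kappa|y-1|$, then $b\,|\partial[\varphi]|\lesssim n^{-1/4}S$.
\end{lemma}

\begin{proof}
We construct an extension $F$ as in \eqref{eq:ext} with
$$|F|\le C\kappa(|x|^2-1)^2,\qquad\|\nabla F\|_2^2\lesssim A_1/\sqrt n.$$
The first bound gives $b\|F\|_1\lesssim b\kappa(n^{-2}+\bar A_2)\lesssim1/n$, so the lemma will follow from \eqref{eq:ext}.

Suppose first that $\min\rho_0\le1/(10\sqrt n)$. Then $L$ lies in a slab of this half-width, so $\rho_0\le\frac12$ on at least half of the sphere. By \eqref{eq:inner}, $1/n\lesssim A_1$. For $F=\varphi(|x|^2)$ we then have $\|\nabla F\|_2^2\lesssim\kappa^2(n^{-2}+\bar A_2+\bar A_3)\lesssim A_1/n$.

Otherwise, $\xi=1/\rho_0$ is at most $10\sqrt n$. Take
$$F=\varphi\big(1+(|x|^2-1)_+\big)+\varphi\big(1-(\|x\|_L^2-|x|^2)_+\big).$$
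The squared $L^2$ norm of the gradient of the first term is at most $C\kappa^2(\bar A_2+\bar A_3)\lesssim A_1/n$. The gradient of the second term is at most $C(1-y)_+\,|\nabla\|x\|_L|$, and a ray with $y<1$ has mass at most $\xi^{-n\delta}$. So its squared $L^2$ norm is at most
$$C\int w(\xi)\big(\xi^2+|\nabla_{\mathbb S}\xi|^2\big)\dd\theta,\qquad w(\xi)=\xi^{-n\delta}(1-\xi^{-2})_+^2.$$
Let $\mathsf W(\xi)=\int_0^\xi w$. Then $\xi^2w(\xi)\lesssim\eta^2$ and $0\le\mathsf W(\xi)\lesssim\eta^3\le\eta^2/n$. Since a norm is subharmonic, $\Delta_{\mathbb S}\xi\ge-(n-1)\xi$. Hence
$$\int w(\xi)|\nabla_{\mathbb S}\xi|^2\dd\theta=-\int\mathsf W(\xi)\Delta_{\mathbb S}\xi\dd\theta\le n\int\xi\,\mathsf W(\xi)\dd\theta\lesssim\sqrt n\int\eta^2\dd\theta.$$
By \eqref{eq:inner}, this completes the proof.
\end{proof}

\begin{lemma}\label{lem:transfer}
Let $\widetilde Q=\E\ddot V-\Var\dot V$. Then
$$\widetilde Q=Q+O(n^{-1/2}S),\qquad2b\,\partial[y-1]=-4\omega\Cov(\dot V,\ell)+8\omega^2D^2+O(n^{-1/4}S).$$
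\end{lemma}

\begin{proof}
Let $g=\dot\rho_0/\rho_0$ and $g_2=\ddot\rho_0/\rho_0$, where the dots are derivatives in $\tau$. In polar coordinates,
$$\partial[\varphi]=\int\psi g\varphi\dd\theta,\qquad\int\psi\big(g_2+(n-1-by)g^2\big)\dd\theta=\frac{\mathrm d^2}{\mathrm d\tau^2}\Big|_{\tau=0}\sigma(L_\tau)=4\omega^2D^2-Q.$$
The gauge satisfies $N\rho_{\sqrt nt/N}(\theta)=|x|$. So at $t=0$ we have $N=\chi\Theta^{-1/2}$, $\dot N=-\sqrt n\,g$ and $\ddot N=-ng_2/N$. It follows that
$$\dot V=-\sqrt n\,\chi\,\Theta^{-1/2}\,\Xi g,\qquad\ddot V=n\big((\Xi-2y\Xi')g^2-\Xi g_2\big).$$
The logarithmic derivative of \eqref{eq:weight} is the identity $n\Xi/\Theta+2y\Xi'/\Xi=n-by$. Using it, together with \eqref{eq:weight} and $\E\chi^3=(n+1)\E\chi$, we get
\begin{equation}\label{eq:vars}
\begin{gathered}
\E\ddot V-\E\dot V^2=\frac{c_1}Z(Q-4\omega^2D^2),\\
\E\dot V=-c_2\,\partial[\Theta^{-1/2}],\qquad\E\dot V\ell=-\frac{n+1}2c_2\,\partial[\Theta^{-1/2}(z-1)],
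\end{gathered}
\end{equation}
where $c_2=c_1\E\chi/(Z\sqrt n)=1+O(1/n)$.

Apply \eqref{eq:ext} to $F=\Theta(|x|^2)^{-1/2}-1$, for which $\|F\|_1\lesssim\kappa/n$ and $\|\nabla F\|_2\lesssim\kappa$. This gives $\E\dot V=-2\omega D+O(\sqrt{\kappa S/n})$. Since $\kappa D\lesssim\sqrt S$, the first assertion follows from \eqref{eq:vars}.

Lemma \ref{lem:mismatch} applies to $\varphi=\Theta^{-1/2}(z-1)-\Xi(1)(y-1)$. With \eqref{eq:vars} and Lemma \ref{lem:mom}, it gives
$$4\omega\Cov(\dot V,\ell)=-2b\big(1+O(1/n)\big)\partial[y-1]+8\omega^2D^2+O(n^{-1/4}S).$$
By Lemma \ref{lem:sharp}, $\Cov(\dot V,\ell)^2\le\widetilde Q\Lambda_*$, so $\omega|\Cov(\dot V,\ell)|\lesssim S$. The factor $1+O(1/n)$ can therefore be absorbed in the error term.
\end{proof}

\begin{proof}[Proof of \eqref{eq:goal}]
Insert \eqref{eq:A2} and Lemma \ref{lem:transfer} in the definition of $T$. The terms in $D^2$ cancel, and
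$$T=\widetilde Q-4\omega\Cov(\dot V,\ell)-4\omega^2\Var\ell+(6\omega+8\omega^2)D+O(n^{-1/4}S).$$
Since $S\le2(\widetilde Q+\kappa D)$, the error is at most $\e(\widetilde Q+\kappa D)$ in absolute value, for some $0<\e\lesssim n^{-1/4}$. Lemma \ref{lem:sharp} with $\epsilon=-2\omega/(1-\e)$ gives
$$(1-\e)\widetilde Q-4\omega\Cov(\dot V,\ell)\ge\frac{4\omega^2}{1-\e}(\Var\ell-\Lambda_*).$$
Consequently,
$$T\ge\big(6\omega+8\omega^2-4\omega^2\Lambda(\kappa)\big)D-O(n^{-1/4}\kappa D)=\tfrac23\omega D-O(n^{-1/4}\kappa D)\ge0.$$
This proves \eqref{eq:goal}, and with it Theorem \ref{thm:local}(ii).
\end{proof}

\section{Further remarks}\label{sec:5}

\noindent{\bf 1.} We prove Corollary \ref{cor}. It suffices to consider sequences $a=\Psi_n(R)$, with $n\to\infty$, along which $(R^2-n)/\sqrt{2n}$ tends to some $\zeta\in[-\infty,\infty]$. Ehrhard's inequality gives $p_n(a)\ge q_\Phi(a)$, where $q_\Phi(\Phi(x))=1+x\Phi(x)/\Phi'(x)$.

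If $\zeta=\infty$, then $a\to1$, and both $q_\Phi(a)$ and $q_1(a)$ are asymptotic to $1/(1-a)$.

If $\zeta$ is finite, the central limit theorem gives $a\to\Phi(\zeta)$ and $(n-m_R)/\sqrt{2n}\to\Phi'(\zeta)/\Phi(\zeta)$. The identity in \eqref{eq:qn}, which is valid for every $R$, then gives $q_n(a)\to q_\Phi(\Phi(\zeta))$.

If $\zeta=-\infty$, then $n\delta^2\to\infty$ and $n-m_R\le Cn\delta$. So $\kappa-\beta=o(\delta)$ by \eqref{eq:kb}. Theorem \ref{thm:local}(i) and \eqref{eq:qn} now give $p_n(a)\ge(1-o(1))q_n(a)$.\qed

\smallskip

\noindent{\bf 2.} We have not computed the constant $c$. Our error terms involve powers of $1/\delta$ and are no longer small when $R^2=n-O(\sqrt n)$, so the argument does not give \eqref{eq:main} for sets of measure $\frac12$. It also does not address the measures close to $1$, for which \eqref{eq:conj} predicts that strips are extremal. The exact form of \eqref{eq:conj} for $a>\Psi_n(r_n)$ remains open.

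\end{document}
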